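# Localization in the ground state of interacting fermions on a disordered chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anderson (1958) showed that a random potential can localize a quantum particle, and Fleishman and Anderson (1980) asked whether localization survives interactions. At positive density, Mastropietro (2017) proved ground state localization for strong quasi-periodic potentials. We prove it for random potentials, for spinless fermions on $\mathbb Z$ with nearest-neighbor repulsion. The result covers weak interaction at every disorder strength, and every interaction strength at strong disorder or low density. The infinite-volume ground state is almost surely unique, and all its correlations decay at least like $\exp(-r^\theta)$, where $\theta<1$ can be prescribed.

*Keywords:* Anderson localization, interacting fermions, random-field Heisenberg chain, non-colliding paths, Krein–Rutman theorem.

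## 1. Introduction

Soon after Anderson localization [And58] was understood for a single particle, Fleishman and Anderson [FA80] raised the question of its stability in an interacting Fermi gas. In one dimension every one-particle state is localized [KS80], and Giamarchi and Schulz [GS88] predicted that the ground state remains localized when a repulsion is added. We study the standard model for this question, which is equivalent to the antiferromagnetic XXZ chain in a random field.

Localization was proven for a fixed number of interacting particles in [AW09, CS09]. For the ferromagnetic XXZ chain it was proven in energy windows of fixed size above the fully polarized state [BW17, EKS18, EK24]. These results concern zero density. At positive density there are results for impenetrable bosons, which reduce to free fermions [SW16], and for the dilute gas in the pieces model, where there is no tunneling [KV14]. Imbrie [Imb16] derived many-body localization for a strongly disordered spin chain from an unproven assumption on level spacings, and [DGHP24] proved absence of normal heat conduction without that assumption.

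Closest to our work is [Mas17], which proves exponential decay of ground state correlations for a strong quasi-periodic potential and a weak interaction. That proof uses a Diophantine condition, which random potentials do not satisfy. We know of no earlier proof for a random potential at positive density in infinite volume.

Our main tool comes from the work of Jansen and Jung [JJ14] on the quantum jellium. They order the fermions, so that the Feynman–Kac formula becomes a positive sum over non-colliding paths, and apply the Krein–Rutman theorem to a transfer operator. We use the same representation with a different cone, namely the functions that increase when particles move to the right. This shows that a small many-body gap forces two low-energy states to have different dipole moments, which is unlikely in a random potential. As a result, the gap on $L$ sites is with high probability at least an inverse power of $L$, although there are $2^L$ levels.

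The second ingredient is a supply of rare intervals across which the chain can be cut at a cost far below this gap. Rare insulating regions are also the basis of [DGHP24]. The Schwarz lemma turns each such interval into a fixed factor of decay. The use of analyticity to bound correlations goes back to [PL74].

Section 2 states the results and Section 3 proves the gap estimate. Section 4 deduces localization, given the rare intervals, which are constructed in Section 5. The appendix collects the results quoted in that construction.

## 2. Model and results

Each site carries a copy of $\mathbb C^2$, with lowering operator $a_x$ and occupation number $n_x=a_x^*a_x$. For a finite interval $\Lambda\subset\mathbb Z$, let
$$
H_\Lambda=\sum_{\{x,x+1\}\subset\Lambda}\bigl(-a_x^*a_{x+1}-a_{x+1}^*a_x+Un_xn_{x+1}\bigr)+\sum_{x\in\Lambda}v_xn_x ,\qquad U\ge 0 .
$$
The Hamiltonian has the same form in the Jordan–Wigner fermions $c_x$. The $v_x$ are bounded i.i.d. random variables with a density bounded by $D$, and they include the chemical potential. The case $U=2$ is the Heisenberg antiferromagnet.

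We write $E(H)=\inf\operatorname{spec}H$. The *gap* of $H_\Lambda$ is the difference of its two lowest eigenvalues, counted with multiplicity and over all particle numbers. Our first result has no restriction on the parameters.

**Theorem 2.1 (Many-body gap).** *For all $U\ge0$ and $\gamma>0$,*
$$\mathbb P\bigl(\operatorname{gap}H_\Lambda\le\gamma\bigr)\le 3|\Lambda|^2\sqrt{D\gamma}.$$

We express localization as insensitivity to the surroundings. An *extension* of $H_J$ is an operator
$$H=H_J+G+H_{\rm out}\quad\text{on }(\mathbb C^2)^{\otimes J}\otimes\mathcal K .$$
Here $\mathcal K$ is a separable Hilbert space, and $H_{\rm out}$ is self-adjoint and bounded below on $\mathcal K$. The operator $G$ is bounded and self-adjoint, and acts on $\mathcal K$ and the two end sites of $J$. A ground state of $H$ is the state given by an eigenvector with eigenvalue $E(H)$.

Call $J=[x-r,x+r]$ *$\delta$-insulated* if, for ground states $\omega,\omega'$ of any two extensions,
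$$
|\omega(AB)-\omega'(A)\,\omega(B)|\le\delta\,\|A\|\,\|B\| \tag{2.1}
$$
whenever $A$ acts on $[x-r/2,x+r/2]$ and $B$ acts on the space $\mathcal K$ of the first extension.

**Theorem 2.2 (Localization).** *Fix $\theta\in(0,1)$, $q>1$ and the law of $v_0$. There is a $U_0>0$ for which the following holds. Assume one of two conditions:*

*(a) $U\le U_0$;*

*(b) $U\ge0$ is arbitrary, and $\mathbb P(v_0\ge2+u)\ge p$ for some $u>0$ and $p\in(0,1)$ with*
$$
\kappa>\frac{2q+8}{1-\theta}\,\log\frac1p,\qquad\text{where }\cosh\kappa=1+\frac u4 . \tag{2.2}
$$
*Then for all large $r$, the interval $[x-r,x+r]$ is $\exp(-r^\theta)$-insulated with probability at least $1-r^{-q}$.*

Condition (a) allows arbitrarily weak disorder and any chemical potential. Condition (b) covers two regimes, with thresholds independent of $U$.

* *Strong disorder.* Let $v_x=\lambda\xi_x-\mu$, where $\mathbb P(\xi_0>0)>0$ and $\mu$ is fixed. We can keep $p$ fixed and let $u\to\infty$ with $\lambda$, so (2.2) holds for large $\lambda$.
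* *Low density, at any disorder.* Let $v_x=2+\xi_x-\mu$, where $\min\operatorname{supp}\xi_0=0$. With $u=\mu$ we have $\log(1/p)=O(\mu)$ and $\kappa\sim\sqrt{\mu/2}$, so (2.2) holds for small $\mu>0$.

A ground state of the infinite chain is a state with $\omega(A^*[H_\Lambda,A])\ge0$ for every local $A$ and all large $\Lambda$.

**Corollary 2.3.** *Under the assumptions of Theorem 2.2, the following hold almost surely.*

*(i) The infinite chain has exactly one ground state $\omega$. It is the limit of the ground states of $H_\Lambda$ as $\Lambda\uparrow\mathbb Z$.*

*(ii) For each $x$ there is a finite $r_x$ such that, for all $r\ge r_x$,*
$$|\omega(AB)-\omega(A)\omega(B)|\le e^{-r^\theta}\|A\|\|B\|$$
*if $A$ acts on $[x-r/2,x+r/2]$ and $B$ acts outside $[x-r,x+r]$. Moreover $|\omega(c_x^*c_y)|\le e^{-r^\theta}$ if $|x-y|>r\ge r_x$.*

*(iii) Close $[-r,r+1]$ into a ring, with a phase $e^{i\phi}$ in the new term $a_{r+1}^*a_{-r}$. For $r\ge r_0$, the ground state energy satisfies $|E(\phi)-E(0)|\le|\phi|\,e^{-r^\theta}$.*

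Part (iii) is Kohn's criterion for an insulator [Koh64].

We add two remarks. First, $\omega$ has positive density whenever $\min\operatorname{supp}v_0<2$. By uniqueness, $\omega$ is covariant under shifts, so its density is $\mathbb E\,\omega(n_0)$. If this vanished, $\omega$ would be the vacuum. But the vacuum is not a ground state, because the one-particle operator has negative spectrum.

Second, the prediction of [GS88] goes further than our theorem. We do not reach $\theta=1$, and we do not treat strong interaction together with weak disorder at general densities. We make no claim about excited states.

## 3. Tools

Throughout this section $\Lambda=\{1,\dots,L\}$.

### 3.1. Path integrals

Fix a particle number $0<N<L$. The configurations form the Weyl chamber
$$W_N=\{X=(x_1,\dots,x_N):1\le x_1<\dots<x_N\le L\}.$$
With the coordinatewise order, $W_N$ is a distributive lattice. The off-diagonal elements of $H_\Lambda$ on $\ell^2(W_N)$ are nonpositive and connect $W_N$. Hence the lowest eigenvalue $E_N$ is simple, with a normalized eigenvector $\Omega>0$. We set $\Omega=0$ outside $W_N$.

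**Lemma 3.1.** *For all $X,Y\in\mathbb Z^N$,*
$$\Omega(X\vee Y)\,\Omega(X\wedge Y)\ge\Omega(X)\,\Omega(Y). \tag{3.1}$$

*Proof.* Nonnegative functions with this property are called log-supermodular. The class is closed under products and limits. By the four functions theorem [AD78], it is also closed under summation over some of the coordinates. It contains every nonnegative function of one coordinate, and every log-concave function of the difference of two coordinates.

For $0<\tau\le1$, put $k(0)=1$, $k(\pm1)=\tau$ and $k=0$ otherwise. Put $g(d)=0$ for $d\le0$, $g(1)=e^{-\tau U}$ and $g(d)=1$ for $d\ge2$. Both sequences are log-concave, the second because $U\ge0$. The transfer operator
$$
T_\tau(X,Y)=\prod_{j=1}^N\mathbf 1_\Lambda(x_j)\,e^{-\tau v_{x_j}}\,k(x_j-y_j)\prod_{j=1}^{N-1}g(x_{j+1}-x_j)
$$
equals $1-\tau H_\Lambda+O(\tau^2)$ on $\ell^2(W_N)$.

The function $T_\tau^n\mathbf 1_{W_N}$ is a sum over non-colliding paths with a log-supermodular weight, so it is log-supermodular. Taking $\tau=t/n$ and $n\to\infty$, the same holds for $e^{-tH_\Lambda}\mathbf 1_{W_N}$. After normalization this converges to $\Omega$ as $t\to\infty$. ∎

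The ground state defines a Markov chain on $W_N$, reversible with respect to $\nu=\Omega^2$, with generator
$$
\mathcal Lf(X)=-\frac{(H_\Lambda-E_N)(\Omega f)}{\Omega}(X)=\sum_{j,\pm}\frac{\Omega(X\pm e_j)}{\Omega(X)}\bigl(f(X\pm e_j)-f(X)\bigr).
$$
Suppose $X\le Y$ and $x_j=y_j$. By (3.1), particle $j$ jumps to the right at least as fast in $Y$ as in $X$, and to the left at most as fast. Couple two copies of the chain so that they make the same jump whenever possible. This coupling preserves the order, so $e^{t\mathcal L}$ maps increasing functions to increasing functions.

### 3.2. Krein–Rutman theorem

We need the finite-dimensional case of [KR48]. If a linear map preserves a closed, pointed convex cone with nonempty interior, then its spectral radius is an eigenvalue, with an eigenvector in the cone.

Let $M=\sum_x x\,n_x$ be the dipole moment.

**Lemma 3.2.** *Let $E_N+\Delta$ be the second eigenvalue on $\ell^2(W_N)$. There are unit vectors $\psi_\pm$, with mean energy at most $E_N+\Delta$, such that*
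$$\langle\psi_+,M\psi_+\rangle-\langle\psi_-,M\psi_-\rangle\ge1 .$$

*Proof.* Consider real functions on $W_N$ modulo constants. The increasing ones form a closed, pointed cone, with $\sum_jx_j$ in its interior. The map $e^{\mathcal L}$ preserves this cone and has spectral radius $e^{-\Delta}$ on the quotient. Hence there is a nonzero increasing $f$ with $\nu(f)=0$ and $\mathcal Lf=-\Delta f$.

The positive and negative parts $f_\pm$ are both nonzero. Their supports are disjoint, so $\langle f_+,\mathcal Lf_-\rangle_\nu\ge0$. Therefore
$$-\langle f_\pm,\mathcal Lf_\pm\rangle_\nu\le\Delta\,\|f_\pm\|_\nu^2 .$$
Thus the normalized vectors $\psi_\pm\propto f_\pm\Omega$ satisfy the energy bound.

The function $f_+^2$ is increasing and $f_-^2$ is decreasing. By (3.1) and the FKG inequality [FKG71], the measure $\psi_+^2$ stochastically dominates $\nu$, and $\nu$ dominates $\psi_-^2$. So there is a coupling $X^+\ge X^-$ of $\psi_+^2$ and $\psi_-^2$. The supports are disjoint, so $X^+\ne X^-$ always. Hence $\sum_jx_j^+\ge\sum_jx_j^-+1$. ∎

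The remaining step uses the concavity of the energy in the random field, as in [AW90].

*Proof of Theorem 2.1.* Let $o_x$ be the oscillation of $\langle\psi,n_x\psi\rangle$ over all unit vectors with mean energy at most $E(H_\Lambda)+\gamma$.

If the gap is at most $\gamma$, then either two particle numbers have such vectors, or Lemma 3.2 applies in the sector of the ground state with $\Delta\le\gamma$. In both cases $\sum_xx\,o_x\ge1$.

Let $\varphi(t)$ be the ground state energy as a function of $t=v_x$, with the other potentials fixed. It is concave, with slopes in $[0,1]$. For $\psi$ as above and $s>0$, the variational principle gives
$$\varphi(t\pm s)\le\varphi(t)+\gamma\pm s\langle\psi,n_x\psi\rangle .$$
Hence
$$s\,o_x\le 2\varphi(t)-\varphi(t+s)-\varphi(t-s)+2\gamma .$$
The second difference on the right is nonnegative, and its integral over $t\in\mathbb R$ is at most $s^2$. Thus $\mathbb E\,o_x\le Ds+2\gamma/s$, and the best $s$ gives $\mathbb E\,o_x\le3\sqrt{D\gamma}$. Markov's inequality completes the proof. ∎

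## 4. Localization

Let $R>1$. We call an interval $S$ an *$(\varepsilon,R)$-link* if there are a unitary $\mathcal O$ and a self-adjoint $W$, both acting on the interior sites of $S$, with two properties.

* **(L1)** The operator $\mathcal O^*H_S\mathcal O-W$ is a sum of two operators acting on complementary subintervals of $S$.
* **(L2)** For every extension $H$ of $H_S$ and every $s\in[-R,R]$,
$$E\bigl(\mathcal O^*H\mathcal O+(s-1)W\bigr)\ge E(H)-\varepsilon .$$

Thus $s=1$ is the original chain and $s=0$ is the chain cut at $S$. Being a link depends only on the potential in $S$.

It suffices to check (L2) for finite-dimensional $\mathcal K$. Indeed, we may compress to increasing finite-dimensional subspaces whose union is a form core for $H_{\rm out}$, and both energies converge.

**Proposition 4.1.** *Under the assumptions of Theorem 2.2 there are $R>1$, $\eta<1-\theta$ and $C$ with the following property. For all large $r$, an interval of a suitable length at most $C\log r$ is a $(Cr^{-2q-8},R)$-link with probability at least $r^{-\eta}$.*

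This is proven in Section 5. The next statement is deterministic.

**Proposition 4.2.** *Let $J=[-r,r]$ with $r^2\ge(R+1)/(R-1)$, and suppose $\operatorname{gap}H_J\ge\gamma>0$. Suppose that each of $(-r,-r/2)$ and $(r/2,r)$ contains $m$ disjoint $(\varepsilon,R)$-links, where $\varepsilon\le\gamma/(16r^2)$. Then $J$ is $\delta$-insulated with*
$$\delta=15R^{-m}+60\,re^{-r}.$$

*Proof.* Conjugate all Hamiltonians by the unitaries of the links. These commute with the observables in (2.1). Number the links outward on each side, and let $W_j$ be the sum of the operators $W$ of the two $j$-th links. For an extension $H$ of $H_J$ and $z\in\mathbb C^m$, set
$$H(z)=H+\sum_{j=1}^m(z_j-1)W_j .$$
Its real part is $H(\operatorname{Re}z)$. We apply (L2) to one link at a time, treating the others as part of the extension. This gives
$$
\operatorname{Re}H(z)\ge E(H)-2m\varepsilon\qquad\text{if all }|z_j|\le R. \tag{4.1}
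$$

*Step 1: the inner blocks have a gap.* By (L1), $H-W_j=K_j+G_j$, where $K_j$ acts between the two $j$-th cuts and $G_j$ acts on everything else. The operator $K_j$ is the same for all extensions.

Put $E=E(H_J)$ and $H^s=H_J+(s-1)W_j$, so that $H^s\ge E-2\varepsilon$ for $|s|\le R$. Since $H^0=\frac12(H^1+H^{-1})$, the second eigenvalue of $H^0$ is at least $E+\gamma/2-\varepsilon$.

We also have $H^1=(1-R^{-1})H^0+R^{-1}H^R$. Taking the expectation in the ground state of $H^1$ gives $E(H^0)\le E+2\varepsilon/(R-1)$. Hence $H^0$ has gap at least $\gamma/4$, and so does its summand $K_j$.

*Step 2: two copies.* Let $H,H'$ be two extensions, shifted to have ground state energy zero. Let $\Psi$ be the tensor product of the vectors that give $\omega$ and $\omega'$. Put
$$\mathbf H(z)=H(z)\otimes1+1\otimes H'(z),\qquad \mathbf A=A\otimes1-1\otimes A,\qquad \mathbf B=B\otimes1,$$
where $\|A\|=\|B\|=1$. With $T=4r/\gamma$, define the entire function
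$$F(z)=\bigl\langle\Psi,\,e^{-T\mathbf H(z)}\,\mathbf A\mathbf B\,e^{-T\mathbf H(z)}\,\Psi\bigr\rangle .$$
Then $F(1,\dots,1)=\omega(AB)-\omega'(A)\omega(B)$.

By (4.1) and $m\le r$, we have $\operatorname{Re}\mathbf H(z)\ge-4m\varepsilon\ge-1/T$ on the polydisc of radius $R$. So $\|e^{-T\mathbf H(z)}\|\le e$ and $|F|\le2e^2$ there.

Now let $z$ lie in the polydisc, with $z_1=\dots=z_{j-1}=1$ and $z_j=0$. Then $\mathbf H(z)=\mathbf K+\mathbf G(z)$, where $\mathbf K$ is the sum of two copies of $K_j-E(K_j)$, and $\mathbf G(z)$ acts on the complementary tensor factor. Since $\mathbf K$ has eigenvalue zero, $\operatorname{Re}\mathbf G(z)\ge-1/T$.

Let $\Pi$ be the ground state projection of $\mathbf K$. Step 1 gives $\|e^{-T\mathbf K}-\Pi\|\le e^{-r}$. Both copies have the same inner ground state, so $\Pi\mathbf A\Pi=0$. As $\mathbf B$ acts on the outer factor,
$$|F(z)|\le e^2\,\bigl\|e^{-T\mathbf K}\mathbf Ae^{-T\mathbf K}\bigr\|\le4e^{2-r}=:\beta .$$

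*Step 3: the Schwarz lemma.* Let $M_j$ be the supremum of $|F(1,\dots,1,z_j,\dots,z_m)|$ over the polydisc. As a function of $z_j$, this is bounded by $M_j$ on $|z_j|\le R$ and by $\beta$ at $z_j=0$. Subtracting the value at zero and applying the Schwarz lemma, we get
$$M_{j+1}\le M_j/R+2\beta .$$
Therefore $|F(1,\dots,1)|\le2e^2R^{-m}+2m\beta\le\delta$. ∎

*Proof of Theorem 2.2.* Take $x=0$ and $\gamma=r^{-2q-5}$. By Theorem 2.1, $\operatorname{gap}H_J\ge\gamma$ outside an event of probability $O(r^{-q-1/2})$. For large $r$, the value $\varepsilon=Cr^{-2q-8}$ is at most $\gamma/(16r^2)$.

Each of $(-r,-r/2)$ and $(r/2,r)$ contains at least $cr/\log r$ disjoint intervals of the length given by Proposition 4.1. They are links independently, each with probability at least $r^{-\eta}$. Fix $\theta<\theta'<1-\eta$. By Chernoff's bound, each side has at least $r^{\theta'}$ links, except with probability $O(\exp(-r^{\theta'}))$. Now apply Proposition 4.2. ∎

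*Proof of Corollary 2.3.* By the Borel–Cantelli lemma, almost surely $[x-r,x+r]$ is $\exp(-r^\theta)$-insulated for every $x$ and all $r\ge r_x$.

For $\Lambda\supset J$, the operator $H_\Lambda$ is an extension of $H_J$. Every infinite-volume ground state also comes from an extension. In its GNS representation, the dynamics has a nonnegative generator that annihilates the cyclic vector [BR81, Prop. 5.3.19]. After we subtract the finitely many terms that touch $J$, this generator commutes with all observables in $J$, and it serves as $H_{\rm out}$.

Thus (2.1) with $B=1$ gives (i), and (2.1) with $\omega'=\omega$ gives the first bound in (ii).

By Theorem 2.1, the ground state of $H_\Lambda$ is almost surely unique. It therefore has a fixed particle number and nonnegative coefficients. In the limit, $\omega(a_y)=0$ and $|\omega(c_x^*c_y)|\le\omega(a_x^*a_y)$. This gives the second bound in (ii).

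For (iii), the ring is an extension of $H_{[-r,r]}$. A gauge transformation moves the phase to the bond $\{0,1\}$. Hence, for almost every $\phi$, $E'(\phi)$ is up to sign a ground state expectation of the current $i(a_0^*a_1-a_1^*a_0)$. The current has norm one, and its expectation vanishes in the real ground state of $H_{[-r,r]}$. By (2.1), $|E'(\phi)|\le e^{-r^\theta}$. ∎

## 5. Construction of links

### 5.1. Barriers

*Proof of Proposition 4.1 in case (b).* Choose $R>1$ so close to $1$ that
$$2+u-(R-1)U\ge R\,(2+u/2).$$
Let $S=[-w,w+1]$, and suppose that $v_x\ge2+u$ at its $2w$ interior sites. Put
$$\mathcal O=1,\qquad \mathsf h=a_0^*a_1+a_1^*a_0,\qquad W=-\mathsf h-Un_0(1-n_1).$$
In $H_S-W$ the terms of the bond $\{0,1\}$ are replaced by $Un_0$, so (L1) holds.

For an extension $H$ and $|s|\le R$,
$$H+(s-1)W\ \ge\ \tilde H:=H-(s-1)\mathsf h-(R-1)Un_0 .$$
Let $\langle\cdot\rangle$ be a ground state of $\tilde H$, and put $\alpha_x=\langle n_x\rangle^{1/2}$. At an interior site,
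$$a_x^*[\tilde H,a_x]=-(\tilde v_x+Un_{x-1}+Un_{x+1})\,n_x+t_-a_x^*a_{x-1}+t_+a_x^*a_{x+1},$$
where $\tilde v_x\ge2+u-(R-1)U$ and $|t_\pm|\le R$. The left side has nonnegative expectation. By $U\ge0$ and the Cauchy–Schwarz inequality,
$$2\cosh(\kappa)\,\alpha_x=(2+u/2)\,\alpha_x\le\alpha_{x-1}+\alpha_{x+1}.$$
Since $\alpha\le1$ at the end sites, the maximum principle gives $\alpha_x\le e^{-\kappa(x+w)}+e^{-\kappa(w+1-x)}$. In particular, $\alpha_0,\alpha_1\le2e^{-\kappa w}$. Consequently
$$E(H)\le\langle H\rangle\le E(\tilde H)+\bigl(8(R+1)+4(R-1)U\bigr)e^{-2\kappa w},$$
which is (L2).

Take $w=\lceil(2q+8)\log r/(2\kappa)\rceil$. The barrier occurs with probability at least $p^{2w}$. By (2.2), this is at least $r^{-\eta}$ for some $\eta<1-\theta$ and all large $r$. ∎

### 5.2. Weak interaction

Here we rotate a stretch of the chain into weakly coupled cells, each with a gap.

Call $\mathsf H=\sum_iK_i+\sum_i\Phi_i$ *weakly coupled* if two conditions hold.

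* Each $K_i$ is self-adjoint on a finite-dimensional cell $i$, with a simple lowest eigenvalue and gap at least $1$.
* Each $\Phi_i$ is self-adjoint on the cells $i-1,i,i+1$, with $\|\Phi_i\|\le c_0$.

The absolute constant $c_0\le1/100$ is fixed in the appendix.

**Lemma 5.1.** *There is an absolute constant $c>0$ with the following property. Let $\mathsf H$ be weakly coupled on the cells $|i|\le n$, with $n$ large. Then there are a unitary $V$ and a self-adjoint $W$, acting on the cells $|i|\le n/4+2$, such that:*

*(i) $V^*\mathsf HV-W$ is the sum of an operator on the cells $i<0$ and an operator on the cells $i\ge0$;*

*(ii) for every self-adjoint $P$ acting on the cells $|i|\ge n-1$ and an additional finite-dimensional space, and for $|s|\le2$,*
$$E\bigl(V^*\mathsf HV+(s-1)W+P\bigr)\ge E(\mathsf H+P)-e^{-cn}.$$

*Proof.* We write $\approx$ for equality up to an error of norm $Ce^{-cn}$, with absolute constants. Let
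$$\Phi=\Phi_{-1}+\Phi_0,\qquad \mathsf H_\sigma=\mathsf H-(1-\sigma)\Phi\quad(0\le\sigma\le1),$$
so that $\mathsf H_0$ is decoupled. By (A2), $\mathsf H_\sigma$ has a unique ground state $\Omega_\sigma$ and gap at least $1/2$.

*Step 1: definition of $V$ and $W$.* We use quasi-adiabatic continuation with a Gaussian filter [HW05]. Let $\tau^\sigma_t$ be the Heisenberg dynamics generated by those terms of $\mathsf H_\sigma$ that lie in $|i|\le n/4$. Let $g$ be the centered Gaussian density of variance $n$. Define
$$X_\sigma=\int g(t)\int_0^t\tau^\sigma_{t'}(\Phi)\,dt'\,dt,\qquad \frac{dV_\sigma}{d\sigma}=iX_\sigma V_\sigma,\qquad V_0=1 .$$
Then
$$Z_\sigma:=\frac{d}{d\sigma}\,V_\sigma^*\mathsf H_\sigma V_\sigma=V_\sigma^*\bigl(\Phi+i[\mathsf H_\sigma,X_\sigma]\bigr)V_\sigma$$
acts on the cells $|i|\le n/4+2$. We claim that
$$
\Phi+i[\mathsf H_\sigma,X_\sigma]\approx\int g(t)\,\tau_t^\sigma(\Phi)\,dt\approx\int g(t)\,e^{it\mathsf H_\sigma}\Phi e^{-it\mathsf H_\sigma}\,dt . \tag{5.1}
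$$
Both errors are time integrals of commutators of $\tau^\sigma_{t'}(\Phi)$ with the terms $\Phi_i$ that straddle $\pm n/4$. For $|t|\le n/(10v_{\rm LR})$ these are exponentially small by (A4). The remaining times have exponentially small Gaussian weight. This proves (5.1).

The last operator in (5.1) has norm at most $2c_0$. It maps $\Omega_\sigma$ to
$$e^{-n(\mathsf H_\sigma-E(\mathsf H_\sigma))^2/2}\,\Phi\Omega_\sigma\approx e_\sigma\Omega_\sigma,\qquad e_\sigma:=\langle\Omega_\sigma,\Phi\Omega_\sigma\rangle .$$
Thus $(Z_\sigma-e_\sigma)V_\sigma^*\Omega_\sigma\approx0$.

By first-order perturbation theory and the gap, the ground state projection of $V_\sigma^*\mathsf H_\sigma V_\sigma$ has derivative $\approx0$. Hence $V_\sigma^*\Omega_\sigma\approx\Omega_0$ up to a phase. Put
$$V=V_1,\qquad W=\int_0^1(Z_\sigma-e_\sigma)\,d\sigma .$$
Then
$$
V^*\mathsf HV=\mathsf H_0+W+\text{const},\qquad\|W\|\le\tfrac1{16},\qquad W\Omega_0\approx0 . \tag{5.2}
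$$
This proves (i).

*Step 2: the energy.* Let $f(s,P)=E(\mathsf H_0+sW+P)$. Since $V$ commutes with $P$, it suffices to show $f(s,P)\approx f(0,P)$ for $|s|\le2$.

Let $Q$ be the projection onto $\Omega_0^\perp$. By (5.2), $W\approx QWQ$ and $\|sW\|\le1/8$. Since $\mathsf H_0-E(\mathsf H_0)\ge Q/2$, we obtain $f(s,0)\approx f(0,0)$.

For general $P$, we cut the chain at $k=\lfloor5n/8\rfloor$ by switching off $\Phi_{k-1}+\Phi_k$ linearly. Almost everywhere along this path, the derivative of the energy is minus a ground state expectation of $\Phi_{k-1}+\Phi_k$.

Apply (A3) to the subchain $n/4+3\le i\le n-2$. All other degrees of freedom form one additional cell, and all other terms, including $sW$ and $P$, form the perturbation. It follows that the cost of the cut is $\approx$ a number that depends on neither $s$ nor $P$. The same holds for a second cut at $-k$.

After both cuts, the energy is a function of $s$ plus a function of $P$. Therefore
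$$f(s,P)-f(0,P)\approx f(s,0)-f(0,0)\approx0 .$$
Decreasing $c$ absorbs the constants. ∎

*Proof of Proposition 4.1 in case (a).* Let $\ell$ be a large integer, to be fixed below, and let $U\le U_0:=\ell^{-5}$. Let $h$ be the one-particle operator,
$$(h\phi)(x)=-\phi(x+1)-\phi(x-1)+v_x\phi(x),$$
and let $h_I$ be its restriction to an interval $I$.

*Step 1: good windows.* Divide $\mathbb Z$ into consecutive windows $I_i=[y_i,y_i']$ of $\ell$ sites. Take an orthonormal eigenbasis of $h_{I_i}$. Let $\mathcal L_i$ be spanned by the eigenfunctions with $|\phi(y_i)|\ge|\phi(y_i')|$, and $\mathcal R_i$ by the others. The corresponding projections satisfy
$$
\|P_{\mathcal R_i}\delta_{y_i}\|^2\le\rho_i,\qquad\|P_{\mathcal L_i}\delta_{y'_i}\|^2\le\rho_i,\qquad\text{where }\rho_i=\sum_\phi|\phi(y_i)\phi(y_i')| . \tag{5.3}
$$
Let $\mathcal G_i$ be the event that
$$\rho_i,\rho_{i+1}\le\ell^{-8}\qquad\text{and}\qquad\operatorname{dist}\bigl(0,\operatorname{spec}h_{I_i\cup I_{i+1}}\bigr)\ge2\ell^{-2}.$$
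By (A1), $\zeta:=\mathbb P(\mathcal G_i^c)\le C/\ell$.

The event $\mathcal G_i$ is independent of $(\mathcal G_j)_{j\le i-2}$. If $\zeta\le1/4$, induction on $i$ gives
$$\mathbb P(\mathcal G_i^c\mid\mathcal G_{-n},\dots,\mathcal G_{i-1})\le\frac{\zeta}{1-2\zeta}\le2\zeta .$$
So all the events $\mathcal G_i$ with $|i|\le n$ occur with probability at least $(1-2\zeta)^{2n+1}$. Assume that they do. Let $S$ consist of $I_{-n},\dots,I_{n+1}$ and one more site on each side.

*Step 2: cells.* Let cell $i$ be the Fock space over $\mathcal R_i\oplus\mathcal L_{i+1}$. Let $k_i$ be the compression of $h$ to $\mathcal R_i\oplus\mathcal L_{i+1}$.

By (5.3), $h_{I_i\cup I_{i+1}}$ differs from $h_{I_i}|_{\mathcal L_i}\oplus k_i\oplus h_{I_{i+1}}|_{\mathcal R_{i+1}}$ by a remainder of trace norm at most $4\ell^{-4}$. Hence $\operatorname{dist}(0,\operatorname{spec}k_i)\ge\ell^{-2}$. The second quantization $K_i$ of $\ell^2k_i$ therefore has a unique ground state and gap at least $1$.

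Let $\ell^{-2}\Phi_i$ be the second quantization of the remainder plus $U\sum_{x\in I_i}n_xn_{x+1}$. It acts on the cells $i-1,i,i+1$, and $\|\Phi_i\|\le5\ell^{-2}\le c_0$ for large $\ell$.

In each window of $S$, change the one-particle basis so that the first sites represent $\mathcal L_i$ and the remaining sites represent $\mathcal R_i$. This change is implemented by an even fermionic unitary in the window. Under the Jordan–Wigner transformation, that unitary acts only on the spins of the window.

Let $\mathcal O_1$ be the product of these unitaries. After the rotation each cell is an interval of sites. For every extension $H$ of $H_S$,
$$\ell^2\,\mathcal O_1^*H\mathcal O_1=\sum_{|i|\le n}K_i+\sum_{|i|<n}\Phi_i+P,$$
where $P$ does not act on the cells $|i|\le n-2$.

*Step 3: conclusion.* Let $V$ and $W$ be given by Lemma 5.1. The operators $\mathcal O_1V$ and $\ell^{-2}W$ make $S$ an $(e^{-cn},2)$-link. Take $n=\lceil(2q+8)c^{-1}\log r\rceil$. For large $r$, the probability in Step 1 is at least $r^{-\eta}$ with $\eta\le C'/\ell$. The constant $C'$ does not depend on $\ell$, because $c$ is absolute. We fix $\ell$ so large that $\eta<1-\theta$. ∎

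## Appendix A. Quoted estimates

**(A1) One-particle localization and Wegner's bound** [KS80, AW15]. Let the $v_x$ be i.i.d. with a bounded, compactly supported density. There are $C,c>0$ such that, for every finite interval $I$, all $x,y\in I$ and all $\epsilon>0$,
$$\mathbb E\sum_\phi|\phi(x)\phi(y)|\le Ce^{-c|x-y|},\qquad\mathbb P\bigl(\operatorname{dist}(0,\operatorname{spec}h_I)\le\epsilon\bigr)\le C|I|\epsilon .$$
The sum runs over an orthonormal eigenbasis of $h_I$.

For a sufficiently small absolute constant $c_0$, every weakly coupled $\mathsf H$ has the following three properties. The constants do not depend on the number of cells, their dimensions, or the norms of the $K_i$.

**(A2) Gap** [Yar04, Yar05]. The ground state is unique and the gap is at least $1/2$.

**(A3) Local stability** [HTW22], based on [Yar05]. Let $P$ be any self-adjoint operator on a set of cells $X$, and let $A$ act on a set of cells $Y$. The expectations of $A$ in the ground state of $\mathsf H$ and in any ground state of $\mathsf H+P$ differ by at most
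$$e^{c_1|Y|-c_2\operatorname{dist}(X,Y)}\|A\| ,$$
where $c_1,c_2>0$.

**(A4) Lieb–Robinson bound** [NRSS09]. If $A$ and $B$ each act on at most four cells, at distance $d$ from one another, then
$$\|[e^{it\mathsf H}Ae^{-it\mathsf H},B]\|\le C\|A\|\|B\|\,e^{v_{\rm LR}|t|-d}.$$
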